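\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\wN{N^*}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}

\begin{document}

\title{Nodal and Critical Sets of Elliptic Equations\\ with Square Dini Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much continuity of the coefficients is needed for the nodal sets and critical sets of solutions of elliptic equations in divergence form to have finite Hausdorff measure. Assuming a bound on the doubling index at one small scale, we prove Minkowski estimates of codimension one for nodal sets and of codimension two for critical sets, whenever the mean oscillation $\omega$ of the coefficients satisfies $\int_0^1\omega(r)^2\,dr/r<\infty$. Earlier results required at least a Dini condition. Examples show that the square Dini condition is optimal. The estimates also hold for coefficients in $W^{1,d}$. The proof combines the reduction of doubling indices, used by Lin and Shen in two-dimensional homogenization, with a square sum estimate for the distance from a solution to homogeneous polynomials.

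\medskip

\noindent{\it MSC (2020)}: 35J15, 35B05, 28A75.
\end{abstract}

\section{Introduction}

This paper is concerned with the size of the nodal sets and critical sets of solutions of $\mathcal{L}(u)=0$, where
\begin{equation}\label{op}
\mathcal{L}=-\dv(A(x)\nabla)
\end{equation}
and $A$ is a real, measurable $d\times d$ matrix on $\R^d$, $d\ge2$. Write $A_{x,r}$ for the average of $A$ over $B(x,r)$, and let
\[
\alpha(x,r)=\Big(\fint_{B(x,r)}|A-A_{x,r}|^2\Big)^{1/2},
\qquad \omega(r)=\sup_{x\in\R^d}\alpha(x,r).
\]
We work with the first of the following conditions, together with one of the other two.
\begin{itemize}
\item (ellipticity) For some $\lambda\in(0,1]$ and all $x,\xi\in\R^d$,
\begin{equation}\label{ell}
\langle A(x)\xi,\xi\rangle\ge\lambda|\xi|^2,\qquad |A(x)\xi|\le\lambda^{-1}|\xi|.
\end{equation}
\item (square Dini condition)
\begin{equation}\label{SD}
\int_0^1\omega(r)^2\,\frac{dr}{r}<\infty.
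\end{equation}
\item (critical Sobolev condition) For some $q\in(2,\infty)$,
\begin{equation}\label{Sob}
\int_{\R^d}\int_{\R^d}\frac{|A(x)-A(y)|^q}{|x-y|^{2d}}\,dx\,dy<\infty.
\end{equation}
\end{itemize}
A modulus of continuity $|\log r|^{-\gamma}$ gives \eqref{SD} as soon as $\gamma>1/2$, while the Dini condition requires $\gamma>1$. By Sobolev embedding, \eqref{Sob} holds for all $q>d$ if $\nabla A\in L^d(\R^d)$.

For a weak solution $u$ we put
\[
H(u,x,r)=\min_{c\in\R}\Big(\fint_{B(x,r)}|u-c|^2\Big)^{1/2}.
\]
The nodal set of $u$ is $Z(u)=\{x: u(x)=0\}$. Under \eqref{SD} or \eqref{Sob} solutions need not be differentiable, so we define the critical set by
\begin{equation}\label{crit}
\mathcal{C}(u)=\big\{x:\ u(y)-u(x)=O(|y-x|^{3/2})\ \text{ as } y\to x\big\}.
\end{equation}
For Dini continuous $A$ and the solutions considered here, this is the usual set $\{\nabla u=0\}$; see Remark \ref{Dini-rem}.

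Hardt and Simon \cite{HS} proved, for equations in nondivergence form with continuous leading coefficients, that $\mathcal{H}^{d-1}(Z(u))$ is finite near any point where $u$ vanishes to finite order. See also \cite{Lin,HL}. The $(d-2)$-dimensional measures of singular and critical sets were bounded in \cite{HHL,HHHN} for smooth coefficients. Following \cite{CNV}, Naber and Valtorta \cite{NV1} obtained Minkowski estimates of codimension two for Lipschitz coefficients. Below Lipschitz regularity, unique continuation fails for $d\ge3$ \cite{Miller}, and a doubling condition or a finite order of vanishing has to be assumed. Under a doubling condition, Huang and Jiang \cite{HJ} extended the estimates of \cite{NV1} to H\"older coefficients. Recently, Dini coefficients were treated by Jiang and Wang \cite{JW}, for nodal and critical sets, and by Wang and Zhu \cite{WZ}, for singular sets. To our knowledge, these are the weakest hypotheses under which such estimates were known for \eqref{op} in general dimension. This leaves the problem of finding the exact modulus of continuity for which the estimates hold, which we solve here.

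A Dini condition makes the errors at successive scales summable, so that the normalized blow-ups of a solution converge. Control of this kind on the turning of approximating polynomials is central in \cite{NV1,LS3,HJ}. It is not available under \eqref{SD}. For instance, $u(z)=\operatorname{Im}\big(z\,e^{i\log\log(1/|z|)}\big)$ solves, near $0\in\mathbb{C}$, an equation with $\omega(r)\le C/|\log r|$, and its nodal line winds infinitely often around the origin.

We start instead from the argument of Lin and Shen \cite{LS2} for planar equations with rapidly oscillating coefficients. Their observation is that a solution whose doubling index stays near an integer resembles a homogeneous harmonic polynomial of two variables, so a critical point away from the center forces the index to drop. This step needs no rate of approximation. In higher dimensions it shows that, near a critical point at which the index has dropped, the points at which it has not dropped lie close to a subspace of codimension three (Lemma \ref{drop-lem}). It then remains to count the balls on which a drop occurs. For this we show that, as long as the index is trapped near an integer, the distances from $u$ to homogeneous polynomials are square summable over the scales, and we apply the discrete Reifenberg theorem of \cite{NV2}. The covering scheme is modeled on that of \cite{NV2}, and the separation of growing and decaying modes goes back to Simon \cite{Simon}.

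Our results are as follows.

\begin{thm}\label{main}
Suppose that $A$ satisfies \eqref{ell} and either \eqref{SD} or \eqref{Sob}. For each $N\ge1$ there is $r_0>0$ with the following property. Let $0<r\le r_0$, and let $u\in H^1(B(x_0,4r))$ be a weak solution of $\mathcal{L}(u)=0$.
\begin{enumerate}
\item[\rm(i)] If $d\ge2$ and $0<\fint_{B(x_0,4r)}u^2\le4^N\fint_{B(x_0,r)}u^2$, then for $0<t\le r$,
\begin{equation}\label{main-1}
\big|\{x:\ \dist(x,Z(u)\cap B(x_0,r))<t\}\big|\le C(N)\,r^{d-1}t.
\end{equation}
\item[\rm(ii)] If $d\ge3$ and $0<H(u,x_0,4r)\le2^NH(u,x_0,2r)$, then for $0<t\le r$,
\begin{equation}\label{main-2}
\big|\{x:\ \dist(x,\mathcal{C}(u)\cap B(x_0,r))<t\}\big|\le C(N)\,r^{d-2}t^2.
\end{equation}
\end{enumerate}
The constant $C(N)$ depends only on $d$, $\lambda$, $N$, and on $q$ in the case of \eqref{Sob}. In the case of \eqref{SD}, $r_0$ depends only on $d$, $\lambda$, $N$ and $\omega$.
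\end{thm}

If $u$ does not vanish to infinite order at $x_0$, then the hypothesis in (i) holds, for some $N$, along a sequence $r\to0$. Hence $Z(u)$ has finite $\mathcal{H}^{d-1}$ measure near $x_0$. In the same way, $\mathcal{C}(u)$ has finite $\mathcal{H}^{d-2}$ measure near $x_0$ if $u-u(x_0)$ does not vanish to infinite order there. Under \eqref{SD} both sets are also rectifiable; see Remark \ref{rect-rem}. The next theorem shows that \eqref{SD} cannot be weakened.

\begin{thm}\label{sharp}
Let $\sigma$ be a nondecreasing function on $(0,1]$ such that $\sigma(r)\ge r^{1/4}$ and $\int_0^1\sigma(r)^2\,dr/r=\infty$. For every $d\ge2$ there is a symmetric matrix $A$ satisfying \eqref{ell} and
\[
|A(x)-A(y)|\le C\sigma(|x-y|)\quad\text{ for } 0<|x-y|\le1,
\]
a solution $u$ of $\mathcal{L}(u)=0$ in $\R^d$, and a ball $B$, such that
\begin{equation}\label{all-doubling}
0<H(u,x,2r)\le CH(u,x,r)\quad\text{ for all } x\in\R^d \text{ and } r>0,
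\end{equation}
and $\mathcal{H}^{d-1}(Z(u)\cap B)=\infty$. If $d\ge3$, there is also a solution $u$ satisfying \eqref{all-doubling} with $\mathcal{H}^{d-2}(Z(u)\cap\mathcal{C}(u)\cap B)=\infty$.
\end{thm}

Adding $r^{1/4}$ to a modulus does not affect the square Dini condition. Among moduli $\sigma\ge r^{1/4}$, this condition is therefore necessary and sufficient for the finiteness statements above. The same condition is known to govern the boundary behavior of asymptotically conformal maps \cite{Carleson,ABL}, which is closely related to the planar case of (i), and the absolute continuity of elliptic measure \cite{FJK}. The proof of Theorem \ref{sharp} uses the classical construction of nonrectifiable quasicircles from lacunary series; see \cite{Becker,Pom}. We do not track the dependence of $C(N)$ on $N$. For recent work on that question for harmonic functions, see \cite{SZ}.

The letters $C$ and $c$ stand for positive constants that may change from line to line. In Sections 3 and 4 they may depend on $d$, $\lambda$, $N$ and $q$.

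\section{Approximation}

We write $B_r=B(0,r)$ and $\|g\|_E=(\fint_E|g|^2)^{1/2}$. If $B(x,s)\subset B(y,r)$, then
\begin{equation}\label{incl}
H(u,x,s)\le(r/s)^{d/2}H(u,y,r),\qquad \alpha(x,s)\le(r/s)^{d/2}\alpha(y,r).
\end{equation}
For a polynomial $p$, let $\|p\|_*$ be the Euclidean norm of its coefficients, and let $[p]=\|p-p(0)\|_*$. On polynomials of bounded degree, and for $1/2\le r\le1$, the quantity $\|p\|_*$ is comparable to $\|p\|_{B_r}$, and $[p]$ is comparable to $H(p,0,r)$.

\begin{lemma}\label{app-lem}
Let $d\ge3$. There exist $\e_*,C>0$, depending only on $d$ and $\lambda$, with the following property. Suppose that $\omega(t)\le\e_*$ for $0<t\le r$, and that $u\in H^1(B(x,r))$ solves $\mathcal{L}(u)=0$. Then there is a solution $v$ of $\dv(A_{x,r}\nabla v)=0$ in $B(x,3r/4)$ such that
\begin{equation}\label{app}
\|u-v\|_{B(x,3r/4)}\le C\alpha(x,r)H(u,x,r).
\end{equation}
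\end{lemma}

\begin{proof}
We may take $B(x,r)=B_1$. Put $\overline{A}=A_{0,1}$. If $\e_*$ is small, Caccioppoli's inequality and the interior $W^{1,p}$ estimate for coefficients with small mean oscillation \cite{CP,Byun} give
\[
\|\nabla u\|_{L^d(B_{3/4})}\le CH(u,0,1).
\]
Let $v$ solve $\dv(\overline{A}\nabla v)=0$ in $B_{3/4}$ with $w=u-v\in H_0^1(B_{3/4})$. Let $\phi\in H_0^1(B_{3/4})$ solve $-\dv(\overline{A}^T\nabla\phi)=w$. The $H^2$ estimate and Sobolev's inequality give $\|\nabla\phi\|_{L^{2d/(d-2)}}\le C\|w\|_{L^2}$. Hence, with all integrals and norms taken over $B_{3/4}$,
\[
\int w^2=\int\langle(\overline{A}-A)\nabla u,\nabla\phi\rangle
\le C\|A-\overline{A}\|_{L^2}\|\nabla u\|_{L^d}\|w\|_{L^2}.
\]
This proves \eqref{app}.
\end{proof}

\begin{lemma}\label{Taylor-lem}
Let $\dv(\overline{A}\nabla v)=0$ in $B_{3/4}$, where $\overline{A}$ is constant and satisfies \eqref{ell}. Let $T$ be the Taylor polynomial of $v$ of degree $\ell$ at $0$. Then, for every polynomial $p$ of degree at most $\ell$ and every $y\in B_{1/2}$,
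\[
|v(y)-T(y)|\le C|y|^{\ell+1}\|v-p\|_{B_{3/4}},\qquad \|T-p\|_*\le C\|v-p\|_{B_{3/4}},
\]
where $C$ depends only on $d$, $\lambda$ and $\ell$.
\end{lemma}

\begin{proof}
By the mean value property on ellipsoids, $v=v*\varphi$ in $B_{1/2}$ for some $\varphi\in C_0^\infty(B_{1/4})$ whose derivatives are bounded in terms of $d$, $\lambda$ and their order. Thus $\nabla^{\ell+1}v=(v-p)*\nabla^{\ell+1}\varphi$ in $B_{1/2}$, and the first estimate follows from Taylor's formula. It implies $\|T-p\|_{B_{1/2}}\le C\|v-p\|_{B_{3/4}}$, which gives the second.
\end{proof}

We shall also approximate measures by planes. For $1\le k<d$ and a finite measure $\nu$ on $\R^d$, let
\[
\beta_\nu(y,t)^2=\inf_\Pi\ t^{-k-2}\int_{B(y,t)}\dist(x,\Pi)^2\,d\nu(x),
\]
where $\Pi$ ranges over the affine $k$-planes.

\begin{thm}\label{Reif}
There exist $\delta_0,D_0>0$, depending only on $d$, with the following property. Let $\{B(x_i,r_i)\}$ be finitely many disjoint balls with $x_i\in B(z,\rho)$ and $r_i\le\rho$, and let $\nu=\sum_ir_i^k\delta_{x_i}$. If
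\begin{equation}\label{Carl}
\int_{B(w,s)}\int_0^s\beta_\nu(y,t)^2\,\frac{dt}{t}\,d\nu(y)\le\delta_0s^k
\end{equation}
for all $w\in\R^d$ and $0<s\le2\rho$, then $\sum_ir_i^k\le D_0\rho^k$.
\end{thm}

\begin{proof}
This is the discrete Reifenberg theorem of Naber and Valtorta \cite[Theorem 3.4]{NV2}, after rescaling.
\end{proof}

\section{Doubling indices and square sum estimates}

In this section $d\ge3$, and $u\in H^1(B_4)$ is a solution of $\mathcal{L}(u)=0$ such that
\begin{equation}\label{standing}
0<H(u,0,4)\le2^NH(u,0,2)\qquad\text{and}\qquad \omega(t)\le\e\ \text{ for } 0<t\le4.
\end{equation}
We use the scales $\theta^j$, where $\theta\in(0,1/16)$. The number $\theta$ will be chosen first, and $\e\le\e_*$ afterwards. Until $\theta$ is fixed, $C$ and $c$ do not depend on it, and constants that do are denoted by $C_\theta$.

For $x\in B_1$ and integers $j\ge0$, put $H_j(x)=H(u,x,\theta^j)$ and $\alpha_j(x)=\alpha(x,\theta^j)$. When $H_{j+1}(x)>0$, the doubling index is
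\begin{equation}\label{index}
\wN_j(x)=\log_{1/\theta}\frac{H_j(x)}{H_{j+1}(x)}.
\end{equation}

\begin{lemma}\label{start-lem}
There is an integer $L\ge2$, depending only on $d$, $\lambda$ and $N$, such that if $\theta$ is small, and $\e$ is small depending on $\theta$, then $H_1(x)\ge\theta^LH_0(x)>0$ for all $x\in B_1$.
\end{lemma}

\begin{proof}
Normalize $u$ so that it has mean zero in $B_4$ and $H(u,0,4)=1$. Apply Lemma \ref{app-lem} in $B_4$. For small $\e$ the resulting function satisfies $\|v\|_{B_3}\le C$ and $H(v,0,2)\ge2^{-N-1}$. The functions that obey these two bounds and solve some constant coefficient equation satisfying \eqref{ell} form a compact subset of $C^\infty_{\rm loc}(B_3)$. All of them are real analytic and nonconstant. By compactness, there are $L\ge2$ and $c>0$ such that
\[
\max_{1\le m\le L-1}|\nabla^mv(x)|\ge c\quad\text{ for } |x|\le1.
\]
Interior estimates give $H(v,x,\theta)\ge c\theta^{L-1}$. Hence $H_1(x)\ge c\theta^{L-1}-C\theta^{-d/2}\e$. Since $H_0(x)\le4^{d/2}$, the lemma follows.
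\end{proof}

Fix an integer $1\le\ell\le L$ and $x\in B_1$, and let $u_j(y)=u(x+\theta^jy)$. Lemma \ref{app-lem} gives a solution $v_j$ of $\dv(A_{x,\theta^j}\nabla v_j)=0$ in $B_{3/4}$ with
\begin{equation}\label{vj}
\|u_j-v_j\|_{B_{3/4}}\le C\alpha_jH_j.
\end{equation}
Let $T_j$ be the Taylor polynomial of $v_j$ of degree $\ell$ at $0$, and set
\[
R_j=\|u_j-T_j\|_{B_{3/4}},\qquad D_j=\theta^{\ell+1}R_j+\theta^{-d/2}\alpha_jH_j.
\]

\begin{lemma}\label{step-lem}
For all $j\ge0$,
\begin{align}
R_j+[T_j]&\le CH_j,\label{s1}\\
\|u_{j+1}-T_j(\theta\,\cdot)\|_{B_1}&\le CD_j,\label{s2}\\
R_{j+1}+\|T_{j+1}-T_j(\theta\,\cdot)\|_*&\le C(D_j+\alpha_{j+1}H_{j+1}).\label{s3}
\end{align}
\end{lemma}

\begin{proof}
To obtain \eqref{s1}, use \eqref{vj} and Lemma \ref{Taylor-lem} with $p=\fint_{B_1}u_j$. With $p=T_j$ instead, we find
\[
\|u_j-T_j\|_{B_\theta}\le\|u_j-v_j\|_{B_\theta}+\sup_{B_\theta}|v_j-T_j|
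\le C\theta^{-d/2}\alpha_jH_j+C\theta^{\ell+1}(R_j+\alpha_jH_j),
\]
which is \eqref{s2}. Finally, \eqref{s2} and \eqref{vj} show that $\|v_{j+1}-T_j(\theta\,\cdot)\|_{B_{3/4}}$ is bounded by the right side of \eqref{s3}. Thus \eqref{s3} follows from Lemma \ref{Taylor-lem}, applied to $v_{j+1}$ with $p=T_j(\theta\,\cdot)$, and from \eqref{s2}.
\end{proof}

The next result says that the index cannot increase past a half-integer as the scale decreases. It takes the place of Theorems 3.1 and 3.2 in \cite{LS2}.

\begin{thm}\label{trap-thm}
Let $\theta$ be small and $\e\le\theta^{L+1+d/2}$. If $H_{j+1}\ge\theta^{\ell+1/2}H_j>0$, then
\begin{equation}\label{trap}
[T_{j+1}]\ge cH_{j+1}\qquad\text{and}\qquad H_{j+2}\ge\theta^{\ell+1/4}H_{j+1}.
\end{equation}
\end{thm}

\begin{proof}
By \eqref{s1}, $D_i\le C\theta^{\ell+1}H_i$ for every $i$. In particular, $D_j\le C\theta^{1/2}H_{j+1}$. By \eqref{s2} and \eqref{s3},
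\[
H_{j+1}\le C[T_j(\theta\,\cdot)]+CD_j\le C[T_{j+1}]+C\theta^{1/2}H_{j+1}.
\]
This gives the first inequality. Next, $[T_{j+1}(\theta\,\cdot)]\ge\theta^\ell[T_{j+1}]$, since $T_{j+1}$ has degree at most $\ell$. Using \eqref{s2} with $j+1$ in place of $j$, we obtain
\[
H_{j+2}\ge c[T_{j+1}(\theta\,\cdot)]-CD_{j+1}\ge(c\theta^\ell-C\theta^{\ell+1})H_{j+1}\ge\theta^{\ell+1/4}H_{j+1}
\]
for small $\theta$.
\end{proof}

By Lemma \ref{start-lem} and Theorem \ref{trap-thm}, all the indices are defined, and
\begin{equation}\label{bounded}
\wN_j(x)\le L+\tfrac12\quad\text{ for } x\in B_1 \text{ and } j\ge0.
\end{equation}
Moreover, for $1\le\ell\le L$,
\begin{equation}\label{mono}
\wN_j(x)\le\ell+\tfrac12\quad\Longrightarrow\quad\wN_i(x)\le\ell+\tfrac14\ \text{ for all } i>j.
\end{equation}
Taking $\ell=1$, we see that $\wN_j(x)\le3/2$ for a single $j$ implies $\inf_i\theta^{-5i/4}H_i(x)>0$. Therefore
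\begin{equation}\label{crit-index}
\wN_j(x)>\tfrac32\quad\text{ for all } x\in\mathcal{C}(u)\cap B_1\text{ and } j\ge0.
\end{equation}

Now let $2\le\ell\le L$. We say that $x$ is \emph{trapped on} $[a,b]$, where $0\le a\le b$ are integers, if $\wN_a(x)\le\ell+\frac12$ and $\wN_b(x)>\ell-\frac12$. By \eqref{mono}, used for $\ell$ and $\ell-1$, this implies
\begin{equation}\label{pinch}
\theta^{\ell+1/2}H_j\le H_{j+1}\le\theta^{\ell-1/2}H_j\quad\text{ for } a\le j\le b.
\end{equation}
Write $T_j=T_j(0)+Q_j+P_j$, where $P_j$ is homogeneous of degree $\ell$ and $Q_j$ collects the terms of degrees $1,\dots,\ell-1$. Define
\[
\rho_j=R_j/H_j,\qquad\kappa_j=\|Q_j\|_*/H_j,\qquad\eta_j(x)=\rho_j+\kappa_j.
\]
Then $\eta_j\le C$ by \eqref{s1}, and
\begin{equation}\label{near-hom}
\|u_j-T_j(0)-P_j\|_{B_{3/4}}\le C\eta_jH_j.
\end{equation}

\begin{thm}\label{square-thm}
Let $\theta$ be small. Suppose that $x$ is trapped on $[a,b]$, and that $a+m\le a'\le b'\le b-m$ for some $m\ge0$. Then
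\begin{equation}\label{square}
\sum_{j=a'}^{b'}\eta_j(x)^2\le C_\theta\Big\{4^{-m}+\e^2+\sum_{j=a'}^{b'}\alpha_j(x)^2\Big\}.
\end{equation}
\end{thm}

\begin{proof}
Let $a\le j\le b$. Divide \eqref{s3} by $H_{j+1}$ and use the first inequality in \eqref{pinch}. The coefficient of $\rho_j$ is at most $C\theta^{1/2}$, so for small $\theta$,
\begin{equation}\label{rec-1}
\rho_{j+1}\le\tfrac12\rho_j+C_\theta(\alpha_j+\alpha_{j+1}).
\end{equation}
By \eqref{s3} we also have
\[
\theta^{\ell-1}\|Q_j\|_*\le\|Q_j(\theta\,\cdot)\|_*\le\|Q_{j+1}\|_*+C(D_j+\alpha_{j+1}H_{j+1}).
\]
Divide by $\theta^{\ell-1}H_j$ and use the second inequality in \eqref{pinch}. The coefficients of $\kappa_{j+1}$ and $\rho_j$ are at most $\theta^{1/2}$ and $C\theta^2$, so
\begin{equation}\label{rec-2}
\kappa_j\le\tfrac12\kappa_{j+1}+\rho_j+C_\theta(\alpha_j+\alpha_{j+1}).
\end{equation}
We iterate \eqref{rec-1} forward from $a$ and \eqref{rec-2} backward from $b+1$. Since $\rho_a,\kappa_{b+1}\le C$, this gives
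\[
\rho_j\le C2^{a-j}+C_\theta\sum_{n=a}^j2^{n-j}\alpha_n,\qquad
\kappa_j\le C2^{j-b}+C_\theta\sum_{i=j}^b2^{j-i}(\rho_i+\alpha_i+\alpha_{i+1}).
\]
Insert the first bound into the second, and note that $\sum_{i\ge\max(j,n)}2^{j+n-2i}\le C2^{-|j-n|}$. We obtain
\begin{equation}\label{eta-point}
\eta_j\le C_\theta\Big\{2^{a-j}+2^{j-b}+\sum_{n\ge0}2^{-|j-n|}\alpha_n\Big\}.
\end{equation}
The square of the last sum is at most $3\sum_n2^{-|j-n|}\alpha_n^2$. Summing over $a'\le j\le b'$, and using $\alpha_n\le\e$ for $n\notin[a',b']$, we arrive at \eqref{square}.
\end{proof}

We now fix $\theta$, depending only on $d$, $\lambda$ and $N$, so that the preceding results hold for all $\ell\le L$. From here on constants may depend on $\theta$.

\begin{lemma}\label{plane-lem}
Let $2\le\ell\le L$, $x\in B_1$ and $j\ge0$. There is an affine $(d-2)$-plane $\Pi$ such that
\begin{equation}\label{plane}
\dist(x',\Pi)\le C\theta^j\big(\eta_j(x)+\eta_j(x')\big)\quad\text{ for all } x'\in B_1\cap B(x,\theta^j/4).
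\end{equation}
\end{lemma}

\begin{proof}
We omit the subscript $j$ and use primes for objects attached to $x'$. We may assume that $\eta$ is less than a small constant, since otherwise any plane through $x$ will do. By \eqref{incl} and \eqref{bounded}, $H(u,x,\frac34\theta^j)\ge cH$. Together with \eqref{near-hom}, this gives $\|P\|_*\ge cH$. Since $B(x',\theta^{j+1})\subset B(x,\theta^j)$, we also get $H'\le CH$ from \eqref{incl} and \eqref{bounded}.

Let $e=\theta^{-j}(x'-x)$. Since $|e|<1/4$, we may compare \eqref{near-hom} at $x$ and at $x'$ on the ball $B(x',\theta^j/2)$, and obtain
\[
[P(\cdot+e)-P']\le C(\eta+\eta')H.
\]
The homogeneous part of degree $\ell-1\ge1$ of $P(\cdot+e)-P'$ is $e\cdot\nabla P$. Hence
\begin{equation}\label{almost-inv}
\|e\cdot\nabla P\|_*\le C(\eta+\eta')\|P\|_*.
\end{equation}

As a homogeneous term in the Taylor series of $v_j$, the polynomial $P$ solves $\dv(A_{x,\theta^j}\nabla P)=0$. A nonzero homogeneous solution of degree $\ell\ge2$ of an elliptic equation with constant coefficients cannot be a function of one linear variable. By compactness, the second largest eigenvalue of the quadratic form $\xi\mapsto\|\xi\cdot\nabla P\|_*^2$ is at least $c\|P\|_*^2$. Let $V$ be spanned by orthonormal eigenvectors for the $d-2$ smallest eigenvalues. Then $\|\xi\cdot\nabla P\|_*\ge c\|P\|_*\dist(\xi,V)$ for all $\xi$. In view of \eqref{almost-inv}, we may take $\Pi=x+V$.
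\end{proof}

\begin{remark}\label{Dini-rem}
Suppose that $A$ is Dini continuous, so that $u\in C^1$ and $\sum_j\alpha_j<\infty$. Clearly $\nabla u=0$ on $\mathcal{C}(u)$. Conversely, let $x\in B_1\setminus\mathcal{C}(u)$. By the local boundedness estimate, $\wN_j(x)\le3/2$ for some $j$, and hence for all large $j$. Take $\ell=1$. Inequality \eqref{rec-1} used only the upper bound on the index, so $\sum_j\rho_j<\infty$. By \eqref{s3} and \eqref{trap}, the vectors $g_j=\theta^{-j}\nabla T_j$ are nonzero and satisfy
\[
|g_{j+1}-g_j|\le C(\rho_j+\alpha_j+\alpha_{j+1})|g_j|
\]
for large $j$. They therefore have a nonzero limit. By \eqref{s1}, $\theta^{-j}H_j$ is bounded away from zero, so $\nabla u(x)\neq0$. Thus $\mathcal{C}(u)=\{\nabla u=0\}$ in $B_1$.
\end{remark}

\section{Proof of Theorem \ref{main}}

We keep the setting of Section 3 and put $k=d-2$. Let $F$ be a subset of $\mathcal{C}(u)\cap B_1$. Let $\mathcal{K}_j$ be the standard grid of half-open cubes of side $\theta^j$. For $K\in\mathcal{K}_j$ put $\gamma_K=\sup_{x\in K\cap F}\alpha_j(x)$, with $\gamma_K=0$ if $K\cap F=\emptyset$. In addition to \eqref{standing}, we assume that either
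\begin{equation}\label{small-D}
\sum_{j\ge0}\omega(\theta^j)^2\le\e^2
\end{equation}
or
\begin{equation}\label{small-S}
\sum_{j\ge0}\sum_{K\in\mathcal{K}_j}\gamma_K^q\le\e^q.
\end{equation}
These two conditions enter only in the following packing estimate.

\begin{lemma}\label{pack-lem}
There exist an integer $m_0\ge2$ and $C_0>0$ such that the following holds for small $\e$ and $2\le\ell\le L$. Let $j_0\ge m_0$. Let $B(x_i,\theta^{j_i})$, $i=1,2,\dots$, be finitely many disjoint balls with $x_i\in F\cap B(z,\theta^{j_0})$ and $j_i\ge j_0$. If each $x_i$ is trapped on $[j_0-m_0,j_i+m_0]$, then
\begin{equation}\label{pack}
\sum_{i\ge1}\theta^{j_ik}\le C_0\theta^{j_0k}.
\end{equation}
\end{lemma}

\begin{proof}
Put $r_i=\theta^{j_i}$, $R=\theta^{j_0}$, $\mu=\sum_ir_i^k\delta_{x_i}$, and
\[
M=\sup\big\{r^{-k}\mu(B(x_i,r)):\ i\ge1,\ r\ge r_i\big\}<\infty.
\]
Each ball $B(x_i,2R)$ contains all the centers. It therefore suffices to prove that $M\le\Lambda:=4D_0$, where $D_0$ is the constant in Theorem \ref{Reif}.

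Suppose that $M>\Lambda$. Choose $i_*$ and $r_{i_*}\le\rho\le2R$ with $\mu(B(x_{i_*},\rho))\ge M\rho^k/2$. Discard the centers outside $B(x_{i_*},\rho)$. By disjointness, the remaining balls have radii at most $\rho$. Let $\nu$ be the restriction of $(\Lambda/M)\mu$ to $B(x_{i_*},\rho)$. It is the measure associated with the disjoint balls $B(x_i,(\Lambda/M)^{1/k}r_i)$, its total mass is at least $2D_0\rho^k$, and
\begin{equation}\label{growth}
\nu(B(x_i,t))\le\Lambda t^k\quad\text{ for } t\ge r_i.
\end{equation}
We shall verify \eqref{Carl}, which contradicts Theorem \ref{Reif}.

For $0<t\le4R$ define $j(t)$ by $\theta^{j(t)+1}<4t\le\theta^{j(t)}$. Since $\theta<1/16$, we have $j(t)\ge j_0-1$. Set $\eta(x_i,t)=\eta_{j(t)}(x_i)$ if $t>r_i$, and $\eta(x_i,t)=0$ otherwise. Let $y$ be one of the centers. If $B(y,t)$ contains no other center, then $\beta_\nu(y,t)=0$. If it does, then by disjointness $r_i<t$ for every $x_i\in B(y,t)$. In both cases Lemma \ref{plane-lem} gives
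\[
\beta_\nu(y,t)^2\le Ct^{-k}\int_{B(y,t)}\big(\eta(y,t)^2+\eta(y',t)^2\big)\,d\nu(y').
\]
Fix $w\in\R^d$ and $0<s\le2\rho$. By Fubini's theorem and \eqref{growth}, for $t\le s$,
\[
\int_{B(w,s)}\beta_\nu(y,t)^2\,d\nu(y)\le C\int_{B(w,2s)}\eta(y,t)^2\,d\nu(y).
\]
Let $I=\{i: x_i\in B(w,2s),\ r_i<s\}$ and $\nu_i=\nu(\{x_i\})$. By \eqref{growth}, $\sum_{i\in I}\nu_i\le\Lambda(4s)^k$. If $r_i<t\le s$, then $j(s)\le j(t)\le j_i$. Integrating in $t$ and applying Theorem \ref{square-thm} with $m=m_0-1$, we find that the left side of \eqref{Carl} is at most
\begin{equation}\label{Carl-1}
C\sum_{i\in I}\nu_i\sum_{j=j(s)}^{j_i}\eta_j(x_i)^2\le C(4^{-m_0}+\e^2)s^k+C\Sigma,
\end{equation}
where
\[
\Sigma=\sum_{i\in I}\nu_i\sum_{j=j(s)}^{j_i}\alpha_j(x_i)^2.
\]

Under \eqref{small-D} we have $\Sigma\le C\e^2s^k$ at once. Suppose that \eqref{small-S} holds. For $K\in\mathcal{K}_j$ with $j\ge j(s)$, let $\nu_K$ be the sum of $\nu_i$ over those $i\in I$ for which $x_i\in K$ and $j_i\ge j$. Then $\nu_K\le C\theta^{jk}$ by \eqref{growth}, and $\sum_{K\in\mathcal{K}_j}\nu_K\le Cs^k$. By H\"older's inequality, with $p=q/(q-2)>1$,
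\[
\Sigma\le\sum_{j\ge j(s)}\sum_{K\in\mathcal{K}_j}\gamma_K^2\nu_K
\le C\e^2\Big(\sum_{j\ge j(s)}\theta^{jk(p-1)}s^k\Big)^{1/p}\le C\e^2s^k.
\]
The constants do not depend on $m_0$ or $\e$. Thus \eqref{Carl-1} yields \eqref{Carl} if $m_0$ is large and $\e$ is small.
\end{proof}

We fix $m_0$ and $C_0$. The next lemma is the higher-dimensional form of Lemma 4.1 in \cite{LS2}.

\begin{lemma}\label{drop-lem}
For every $\tau\in(0,1)$ there is an integer $m_1\ge m_0$ such that the following holds for $2\le\ell\le L$, provided that $\e$ is small depending on $\tau$. Let $j\ge m_1$ and $y\in\mathcal{C}(u)\cap B_1$, and suppose that
\begin{equation}\label{drop-hyp}
\wN_{j-m_1}(y)\le\ell+\tfrac12\qquad\text{and}\qquad\wN_{j+m_0+1}(y)\le\ell-\tfrac12.
\end{equation}
Then the set
\[
G=\big\{x\in B_1\cap B(y,5\theta^j):\ \wN_{j+m_1}(x)>\ell-\tfrac12\big\}
\]
lies within distance $\tau\theta^j$ of an affine subspace of dimension $d-3$.
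\end{lemma}

\begin{proof}
Suppose that the assertion fails for some $\tau$ and $\ell$. Then there are counterexamples $(A^n,u^n,y_n,j_n,G_n)$ with $m_1=n$ and $\e\le1/n$, along a sequence $n\to\infty$. Let
\[
w_n(\xi)=\frac{u^n(y_n+\theta^{j_n}\xi)-c_n}{H(u^n,y_n,\theta^{j_n})},\qquad
\widetilde{G}_n=\theta^{-j_n}(G_n-y_n)\subset B_5,
\]
where $c_n$ is chosen so that $w_n$ has mean zero in $B_1$. By \eqref{drop-hyp} and \eqref{mono},
\[
H(w_n,0,\theta^{-i})\le\theta^{-i(\ell+1/2)}\quad\text{ for } 0\le i\le n.
\]
By Caccioppoli's inequality, a subsequence of $w_n$ converges to a function $h$, weakly in $H^1_{\rm loc}(\R^d)$ and strongly in $L^2_{\rm loc}(\R^d)$. Since $\e\to0$, we may assume that the rescaled coefficients converge in $L^2_{\rm loc}$ to a constant matrix $\overline{A}$. Then $\dv(\overline{A}\nabla h)=0$ in $\R^d$ and $H(h,0,1)=1$. By Liouville's theorem, $h$ is a nonconstant polynomial of degree at most $\ell$. Define
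\[
V=\big\{\xi\in\R^d:\ \nabla^mh(\xi)=0\ \text{ for } 1\le m\le\ell-1\big\}.
\]
We record three properties of the limit.

First, \eqref{crit-index} gives $H(h,0,\theta^i)\le\theta^{3i/2}$ for all $i\ge0$. Thus $\nabla h(0)=0$.

Second, \eqref{drop-hyp} gives $H(h,0,\theta^{m_0+2})\ge\theta^{\ell-1/2}H(h,0,\theta^{m_0+1})>0$. Thus $h-h(0)$ is not homogeneous of degree $\ell$, and so $0\notin V$.

Third, let $\xi$ be a subsequential limit of points of $\widetilde{G}_n$. By \eqref{mono}, applied with $\ell-1$, we have $H(h,\xi,\theta^{i+1})\le\theta^{\ell-1/2}H(h,\xi,\theta^i)$ for all $i\ge0$. Thus $\xi\in V$.

The sets $G_n$ are not empty, so there is a point $\xi_0\in V$. We have $h=h(\xi_0)+P(\cdot-\xi_0)$, where $P\neq0$ is homogeneous of degree $\ell$. Since $\nabla^{\ell-1}P(e)=\nabla^{\ell-1}(e\cdot\nabla P)$ for every vector $e$, it follows that
\[
V=\xi_0+\{e:\ e\cdot\nabla P\equiv0\}.
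\]
Suppose that $\dim V\ge d-2$. After a linear change of variables, $P$ is then a homogeneous harmonic polynomial of two variables. Its gradient vanishes only where both variables vanish. Hence every critical point of $h$ lies in $V$, which contradicts the first two properties. Therefore $\dim V\le d-3$. By the third property, $\widetilde{G}_n$ lies within distance $\tau$ of $V$ for large $n$, contrary to the choice of the counterexamples.
\end{proof}

There is $C_1=C_1(d)$ such that a set $G$ as in Lemma \ref{drop-lem} is covered by at most $C_1\tau^{3-d}$ balls of radius $\tau\theta^j$. Fix an integer $m\ge1$ such that $\tau=\theta^m$ satisfies
\begin{equation}\label{tau}
C_0C_1\tau\le\tfrac12.
\end{equation}
Let $m_1$ be given by Lemma \ref{drop-lem}, and fix $\e$ so small that all the preceding results hold.

Let $J\ge m_1$ be an integer. Denote by $\mathcal{N}(S)$ the least number of balls of radius $\theta^J$ that cover a set $S$. For $1\le\ell\le L$ define
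\[
F(\ell,j)=\big\{x\in F:\ \wN_j(x)\le\ell+\tfrac12\big\}
\]
and
\begin{equation}\label{E}
\mathcal{E}(\ell)=\sup\Big\{\theta^{(J-j)k}\,\mathcal{N}\big(F(\ell,j-m_1)\cap B(z,\theta^j)\big):\ z\in\R^d,\ m_1\le j\le J\Big\}.
\end{equation}
The sets $F(\ell,j)$ increase with $j$ by \eqref{mono}. The numbers $\mathcal{E}(\ell)$ are finite, and $\mathcal{E}(1)=0$ by \eqref{crit-index}.

\begin{lemma}\label{red-lem}
For $2\le\ell\le L$ we have $\mathcal{E}(\ell)\le C(1+\mathcal{E}(\ell-1))$, where $C$ is independent of $J$.
\end{lemma}

\begin{proof}
Put $E=1+\mathcal{E}(\ell-1)$. We first note that for $m_1\le j\le J$ and any $z$,
\begin{equation}\label{lower}
\mathcal{N}\big(F(\ell-1,j+m_1)\cap B(z,5\theta^j)\big)\le CE\,\theta^{(j-J)k}.
\end{equation}
Indeed, cover $B(z,5\theta^j)$ by at most $C$ balls of radius $\theta^{j+2m_1}$. If $j+2m_1\le J$, apply \eqref{E} to each of them. Otherwise each of them lies in a ball of radius $\theta^J$.

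Let $m_1\le j_0\le J$ and $S=F(\ell,j_0-m_1)\cap B(z,\theta^{j_0})$. Put $S_0=S\cap F(\ell-1,j_0+m_0)$. By \eqref{lower},
\begin{equation}\label{S0}
\mathcal{N}(S_0)\le CE\,\theta^{(j_0-J)k}.
\end{equation}
For $x\in S\setminus S_0$, let $j_x$ be the largest integer $j\in[j_0,J]$ with $\wN_{j+m_0}(x)>\ell-\frac12$. Then $x$ is trapped on $[j_0-m_0,j_x+m_0]$. By Vitali's lemma there are finitely many points $x_i\in S\setminus S_0$ such that, with $j_i=j_{x_i}$, the balls $B(x_i,\theta^{j_i})$ are disjoint and the balls $B(x_i,5\theta^{j_i})$ cover $S\setminus S_0$. This family satisfies \eqref{pack}. We claim that
\begin{equation}\label{one-ball}
\mathcal{N}\big(S\cap B(x_i,5\theta^{j_i})\big)\le\big(C_1\tau\,\mathcal{E}(\ell)+CE\big)\theta^{(j_i-J)k}.
\end{equation}

If $j_i+m>J$, the left side is at most $C$, and the claim holds. Suppose that $j_i+m\le J$. Then $j_i<J$, so $\wN_{j_i+m_0+1}(x_i)\le\ell-\frac12$, and Lemma \ref{drop-lem} applies with $y=x_i$ and $j=j_i$. Let $G$ be the set in that lemma. The points of $S\cap B(x_i,5\theta^{j_i})$ outside $G$ belong to $F(\ell-1,j_i+m_1)$ and are counted by \eqref{lower}. The set $G$ is covered by at most $C_1\tau^{3-d}$ balls of radius $\theta^{j_i+m}$. Since $S\subset F(\ell,j_i+m-m_1)$, definition \eqref{E} gives
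\[
\mathcal{N}(S\cap G)\le C_1\tau^{3-d}\,\mathcal{E}(\ell)\,\theta^{(j_i+m-J)k}=C_1\tau\,\mathcal{E}(\ell)\,\theta^{(j_i-J)k}.
\]
This proves \eqref{one-ball}.

We sum \eqref{one-ball} over $i$ and use \eqref{pack}, \eqref{tau} and \eqref{S0}. The result is
\[
\theta^{(J-j_0)k}\mathcal{N}(S)\le\tfrac12\mathcal{E}(\ell)+CE.
\]
Taking the supremum over $z$ and $j_0$ and absorbing the first term, we obtain the lemma.
\end{proof}

By induction on $\ell$, $\mathcal{E}(L)\le C$. Since $F=F(L,0)$, and $B_1$ is covered by at most $C$ balls of radius $\theta^{m_1}$, we get $\mathcal{N}(F)\le C\theta^{-Jk}$ for all $J\ge m_1$. Consequently,
\begin{equation}\label{cover}
F\text{ is covered by at most } Ct^{2-d}\text{ balls of radius } t,\quad\text{for every } 0<t\le1.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{main}]
We rescale $B(x_0,r)$ to $B_1$, and first check that the rescaled coefficients meet the smallness conditions above when $r$ is small.

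Suppose that \eqref{SD} holds. By \eqref{incl}, $\omega(t)^2\le C\int_t^{2t}\omega(s)^2\,ds/s$. Hence
\[
\sup_{0<t\le4r}\omega(t)^2+\sum_{j\ge0}\omega(\theta^jr)^2\le C\int_0^{8r}\omega(s)^2\,\frac{ds}{s},
\]
and the right side tends to zero with $r$. This gives \eqref{small-D} and the second condition in \eqref{standing}.

Suppose that \eqref{Sob} holds. By Jensen's inequality,
\begin{equation}\label{Jensen}
\alpha(x,t)^q\le Ct^{-2d}\int_{B(x,t)}\int_{B(x,t)}|A(y)-A(z)|^q\,dy\,dz.
\end{equation}
The absolute continuity of the integral in \eqref{Sob} shows that $\omega(t)\to0$ as $t\to0$. In the rescaled variables, $B(x,\theta^j)\subset3K\cap B_2$ whenever $K\in\mathcal{K}_j$ and $x\in K\cap B_1$. Two points $y,z$ lie in $3K$ for at most $C$ cubes $K\in\mathcal{K}_j$, and for none unless $|y-z|\le C\theta^j$. Summing \eqref{Jensen} and returning to the original variables, we obtain
\[
\sum_{j\ge0}\sum_{K\in\mathcal{K}_j}\gamma_K^q\le C\int_{B(x_0,2r)}\int_{B(x_0,2r)}\frac{|A(y)-A(z)|^q}{|y-z|^{2d}}\,dy\,dz.
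\]
The right side tends to zero with $r$, uniformly in $x_0$. This gives \eqref{small-S}.

Part (ii) now follows from \eqref{cover} with $F=\mathcal{C}(u)\cap B_1$.

To prove (i) we add a variable. The function $U(x,s)=s\,u(x)$ solves $\dv(\widetilde{A}\nabla U)=0$ in the ball of radius $4$ in $\R^{d+1}$, where $\widetilde{A}=\operatorname{diag}(A,1)$. Since $U$ is odd in $s$,
\[
H(U,0,4)^2\le C\fint_{B_4}u^2\le C4^N\fint_{B_1}u^2\le C4^NH(U,0,2)^2.
\]
Thus $U$ satisfies the first condition in \eqref{standing}, with $N$ increased by a dimensional constant. Since $\omega(t)\to0$, the interior $W^{1,p}$ estimates show that $u\in C^{1/2}_{\rm loc}$. Therefore\[
F=(Z(u)\cap B_1)\times\{0\}\subset\mathcal{C}(U).
\]
The mean oscillation of $\widetilde{A}$ on $B((x,s),t)$ is at most $C\alpha(x,t)$. Moreover, the cubes of the grid in $\R^{d+1}$ that meet $\R^d\times\{0\}$ correspond bijectively to the cubes of the grid in $\R^d$. Hence, for small $r$, the smallness conditions hold for $\widetilde{A}$ and $F$. By \eqref{cover} in dimension $d+1$, the set $Z(u)\cap B_1$ is covered by at most $Ct^{1-d}$ balls of radius $t$. This gives \eqref{main-1}.
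\end{proof}

\begin{remark}\label{rect-rem}
Under \eqref{small-D}, the set $\mathcal{C}(u)\cap B_1$ is countably $k$-rectifiable. Indeed, by \eqref{bounded}--\eqref{crit-index} it is contained in the union, over $2\le\ell\le L$ and $a\ge0$, of the Borel sets $S_{\ell,a}$ of points of $B_1$ that are trapped on $[a,b]$ for all $b\ge a$. These sets consist of critical points, so $\nu=\mathcal{H}^k|_{S_{\ell,a}}$ is finite by \eqref{cover}. In particular, its upper density is finite $\nu$-a.e. Letting $b\to\infty$ in \eqref{eta-point}, we see that $\sum_{j\ge a}\sup_{S_{\ell,a}}\eta_j^2<\infty$. By Lemma \ref{plane-lem}, $\int_0^1\beta_\nu(x,t)^2\,dt/t<\infty$ for $\nu$-a.e.\ $x$. A Borel set of finite $\mathcal{H}^k$ measure with this property is rectifiable, by the theorem of Azzam and Tolsa \cite{AT}. Applying this to $U$, we find that $Z(u)\cap B_1$ is countably $(d-1)$-rectifiable in the setting of (i).
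\end{remark}

\section{Proof of Theorem \ref{sharp}}

We identify $\R^2$ with $\mathbb{C}$, and refer to \cite{AIM} for the standard facts on quasiconformal maps used below. Let $a_n=c_*\sigma(32^{-n})$ for $n\ge0$, where $c_*>0$ is small. The sequence $a_n$ is nonincreasing, and $\sum_na_n^2=\infty$. For $y=\operatorname{Im}z>0$ define
\[
g(z)=\sum_{n\ge0}a_ne^{i2^nz},\qquad b(y)=\sum_{n\ge0}a_n\min\big\{2^ny,(2^ny)^{-1}\big\}.
\]
Estimating term by term, we have
\begin{equation}\label{g-bound}
y|g'(z)|+y^2|g''(z)|\le Cb(y)\le Ca_0,
\end{equation}
and the same holds for the partial sums of $g$. We choose $c_*$ so that $2y|g'|\le1/3$ for $g$ and all its partial sums. Let $f$ be the primitive of $e^g$ for which $f(z)-z$ is a power series in $e^{iz}$ without constant term. Following Becker \cite{Becker}, put
\begin{equation}\label{Phi}
\Phi(z)=\begin{cases}f(z)&\text{if }\operatorname{Im}z>0,\\ f(\bar z)+(z-\bar z)f'(\bar z)&\text{if }\operatorname{Im}z<0.\end{cases}
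\end{equation}

\begin{lemma}\label{qc-lem}
The map $\Phi$ extends to a $2$-quasiconformal homeomorphism of $\mathbb{C}$, and the arc $\Phi([0,2\pi])$ has infinite length.
\end{lemma}

\begin{proof}
In the lower half-plane, $\partial_z\Phi=f'(\bar z)$ and $\partial_{\bar z}\Phi=(z-\bar z)g'(\bar z)f'(\bar z)$. Thus $|\partial_{\bar z}\Phi|\le\frac13|\partial_z\Phi|$. Let $\Phi_n$ be defined in the same way from the $n$-th partial sum of $g$. Then $\Phi_n$ is $C^1$ on $\mathbb{C}$, its Jacobian is positive, and $\Phi_n(z)-z$ is bounded. Being a proper local diffeomorphism of the plane, $\Phi_n$ is a homeomorphism, and it is $2$-quasiconformal. We have $\Phi_n(z+2\pi)=\Phi_n(z)+2\pi$, and $\Phi_n\to\Phi$ off the real axis. The first assertion follows from the compactness of normalized quasiconformal maps.

Suppose that the arc has finite length. Then the periodic function $\Phi(x)-x$ has bounded variation over a period. Since $f(z)-z$ is its Poisson integral,
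\[
\sup_{y>0}\int_0^{2\pi}|f'(x+iy)|\,dx<\infty.
\]
On the other hand, $p_y(x)=\operatorname{Re}g(x+iy)$ is a lacunary series with mean zero, so its $L^1$ and $L^2$ norms are comparable \cite[Chapter V]{Zyg}. As $|f'|=e^{p_y}\ge\max(p_y,0)$, we obtain
\[
\int_0^{2\pi}|f'(x+iy)|\,dx\ge\frac12\int_0^{2\pi}|p_y|\,dx\ge c\Big(\sum_na_n^2e^{-2^{n+1}y}\Big)^{1/2}.
\]
The right side tends to infinity as $y\to0$, a contradiction.
\end{proof}

Let $\Psi=\Phi^{-1}$. The maps $\Psi(\zeta_0+\cdot)-\Psi(\zeta_0)$, $\zeta_0\in\mathbb{C}$, are $2$-quasiconformal and fix $0$ and $2\pi$. Hence
\begin{equation}\label{Holder}
|\Psi(\zeta)-\Psi(\zeta')|\le C|\zeta-\zeta'|^{1/2}\quad\text{ for } |\zeta-\zeta'|\le1.
\end{equation}
Define
\[
v=\operatorname{Im}\Psi,\qquad A_0=\det(D\Psi)\,(D\Psi^TD\Psi)^{-1},
\]
with $A_0=I$ on the null set $\Phi(\R)$. The matrix $A_0$ is symmetric, and its eigenvalues lie in $[1/2,2]$. The field $A_0\nabla v$ is $\nabla\operatorname{Re}\Psi$ rotated by a right angle, so $\dv(A_0\nabla v)=0$. Moreover, $Z(v)=\Phi(\R)$.

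\begin{lemma}\label{mod-lem}
We have $|A_0(\zeta)-A_0(\zeta')|\le C\sigma(|\zeta-\zeta'|)$ for $0<|\zeta-\zeta'|\le1$.
\end{lemma}

\begin{proof}
Let $\psi=\partial_{\bar z}\Phi/\overline{\partial_z\Phi}$. Explicitly,
\[
\psi(z)=(z-\bar z)\,g'(\bar z)\,e^{2i\operatorname{Im}g(\bar z)}\quad\text{ for }\operatorname{Im}z<0,
\]
and $\psi=0$ elsewhere. At $\zeta=\Phi(z)$ the matrix $A_0=D\Phi\,D\Phi^T/\det D\Phi$ acts on $\xi\in\mathbb{C}$ by
\[
A_0\xi=\frac{(1+|\psi|^2)\xi+2\psi\bar\xi}{1-|\psi|^2}.
\]
Since $|\psi|\le1/3$, it suffices to estimate the modulus of continuity of $\psi\circ\Psi$. By \eqref{g-bound}, with $y=|\operatorname{Im}z|$,
\begin{equation}\label{psi}
|\psi(z)|+y|\nabla\psi(z)|\le Cb(y).
\end{equation}
For $0<h<1$ put $\vartheta(h)=h^{1/2}+\sup\{a_n:2^n>h^{-1/2}\}$. Splitting the series for $b$ at $2^n=h^{-1/2}$, we get
\[
b(y)\le C\vartheta(h)\max\{1,y/h\}\quad\text{ for all } y>0.
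\]
Let $|z-z'|\le h$. If both points are within $2h$ of the real axis, we use the bound on $|\psi|$ in \eqref{psi}. Otherwise the segment joining them stays at distance at least $h$ from the axis, and we use the bound on $|\nabla\psi|$. In both cases $|\psi(z)-\psi(z')|\le C\vartheta(h)$.

Now let $s=|\zeta-\zeta'|$ be small. By \eqref{Holder} we may take $h=Cs^{1/2}$. Then $h^{1/2}\le Cs^{1/4}\le C\sigma(s)$. If $2^n>h^{-1/2}$, then $32^{-n}\le Cs^{5/4}\le s$, and so $a_n\le c_*\sigma(s)$. Thus $\vartheta(h)\le C\sigma(s)$. For $s$ bounded away from zero the estimate is trivial.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
Let $A(x)=\operatorname{diag}(A_0(x_1,x_2),I_{d-2})$, which has the required modulus of continuity by Lemma \ref{mod-lem}. Consider the solutions
\[
u_1(x)=v(x_1,x_2)\qquad\text{and, if } d\ge3,\qquad u_2(x)=x_3\,v(x_1,x_2).
\]
With $\Gamma=\Phi([0,2\pi])$, we have $\Gamma\times[0,1]^{d-2}\subset Z(u_1)$. By \eqref{Holder}, we also have
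\[
\Gamma\times\{0\}\times[0,1]^{d-3}\subset Z(u_2)\cap\mathcal{C}(u_2).
\]
Since $\mathcal{H}^1(\Gamma)=\infty$, Eilenberg's inequality shows that these two bounded sets have infinite $\mathcal{H}^{d-1}$ and $\mathcal{H}^{d-2}$ measure, respectively.

It remains to check \eqref{all-doubling}. Since $\Psi$ is quasisymmetric, $\osc_{B(\zeta,r)}v$ is comparable to the diameter of $\Psi(B(\zeta,r))$, and
\[
0<\osc_{B(\zeta,2r)}v\le C\osc_{B(\zeta,r)}v.
\]
For $\zeta=(x_1,x_2)$, the oscillation of $u_2$ on $B(x,r)$ is comparable to
\[
r|v(\zeta)|+(|x_3|+r)\osc_{B(\zeta,r)}v.
\]
Hence the oscillations of both $u_1$ and $u_2$ are positive and doubling. The local boundedness estimate gives
\[
c\osc_{B(x,r/2)}u_i\le H(u_i,x,r)\le\osc_{B(x,r)}u_i,
\]
and \eqref{all-doubling} follows.
\end{proof}

\end{document}
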